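\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathscr O}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sJ}{\mathscr J}
\newcommand{\sK}{\mathscr K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\dual}{^{\vee}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

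\begin{document}
\title{A sharp Yang--Yau bound for varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every K\"ahler metric on a projective $n$-fold of general type, with average scalar curvature $-\sigma$, has at least $e^{-C/\sqrt\eps}\vol(K_X)$ Laplace eigenvalues not exceeding $\bigl(\frac{n}{4(n+1)}+\eps\bigr)\sigma$. Here $0<\eps\le1$ and $C$ depends only on $n$. The coefficient $\frac{n}{4(n+1)}$ cannot be lowered. No pointwise curvature bound and no condition on the fundamental group is assumed. The proof balances the osculating flag of a linear system by means of the Hilbert--Mumford criterion.
\end{abstract}
\maketitle

\section{Introduction and summary of main result}

In 1980, extending Hersch's theorem on the sphere \cite{Her}, Yang and Yau \cite{YY} proved that the first eigenvalue of a closed orientable surface, multiplied by its area, is at most linear in the genus. In genus at least two this bounds $\lam_1$ by a multiple of minus the average curvature. The size of the multiple in large genus has been studied by Karpukhin and Vinokurov \cite{KV} and by Ros \cite{Ros2}. In higher dimension topology and volume do not bound $\lam_1$ for Riemannian metrics \cite{CD}. For K\"ahler metrics, Bourguignon, Li and Yau \cite{BLY} found a bound in terms of the degree of a map to projective space.

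We determine here the optimal multiple of the average scalar curvature that bounds the low spectrum of all K\"ahler metrics on varieties of general type, in every dimension. The canonical volume takes the place of the genus, and the low spectrum consists of the $\lam_k$ with $k$ small compared with this volume. The optimal multiple is the one given by complex hyperbolic space.

As applications, we obtain the optimal constant for each positive Kodaira dimension, a bound for all eigenvalues of a polarized metric, and the birational boundedness of the varieties on which $\lam_1$ exceeds the optimal multiple by a fixed amount.

\medskip
We now state the results. Let $(X,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, with Riemannian volume form $dv=\omega^n/n!$. Let $0=\lam_0<\lam_1\le\cdots$ be the eigenvalues of the Laplace--Beltrami operator on functions, and let
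$$\cN(\Lambda)=\#\{k\ge0\mid\lam_k\le\Lambda\}.$$

\begin{defi}
For a coherent sheaf $\sF$ on $X$ we put
\begin{equation}\label{deg}
\deg\sF=4\pi n\,\frac{c_1(\sF)\cdot[\omega]^{n-1}}{[\omega]^n}.
\end{equation}
We let $\sigma=\deg K_X$, and let $\sigma^+\ge0$ be the largest degree of a coherent subsheaf of $\Omega_X$, the zero subsheaf included.
\end{defi}

The normalization is chosen so that
$$\sigma=-\frac1{\Vol(X)}\int_X\Scal\,dv,$$
where $\Scal$ is the Riemannian scalar curvature. We write
\begin{equation}\label{cm}
c_m=\frac{m}{4(m+1)}\qquad\text{and}\qquad
\vol(K_X)=\limsup_{r\to\infty}\frac{n!\,h^0(rK_X)}{r^n}.
\end{equation}

\begin{theo}\label{main}
Given $n$, there is a $C>0$ such that for every projective $n$-fold $X$ of general type, every K\"ahler metric on $X$ and every $0<\eps\le1$,
\begin{equation}\label{count}
\cN\bigl((c_n+\eps)\sigma\bigr)\ge e^{-C/\sqrt\eps}\,\vol(K_X).
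\end{equation}
In particular, for $1\le k<e^{-C}\vol(K_X)$,
\begin{equation}\label{rate}
\lam_k\le\Bigl(\frac{n}{4(n+1)}+\frac{C^2}{\log^2(\vol(K_X)/k)}\Bigr)\,\sigma .
\end{equation}
The constant $c_n$ is optimal: there is a sequence of such K\"ahler manifolds along which $\vol(K_X)\to\infty$ and $\cN(c\sigma)/\vol(K_X)\to0$ for every $c<c_n$.
\end{theo}

The inequality is a case of the following one, which applies to any linear system on any compact K\"ahler manifold.

\begin{theo}\label{general}
Given $m\ge1$, there is a $C>0$ with the following property. Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\ge m$. Let $L$ be a line bundle with $h^0(L)>0$ whose sections define a meromorphic map with image of dimension at most $m$. Then for every $t>0$ with $t\ge\sigma^+$ and every $0<\eps\le1$,
$$\cN\bigl((c_m+\eps)t\bigr)\ge e^{-C/\sqrt\eps}\,\frac{h^0(L)}{(1+t^{-1}\deg L)^m}.$$
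\end{theo}

In our normalization the inequality of \cite{BLY} reads $\lam_1\le\frac{h^0(L)}{h^0(L)-1}\deg L$, for a nontrivial globally generated $L$. When it applies to $K_X$, it gives a coefficient larger than $1$ in \eqref{rate}, while $c_n<1/4$. It was extended to stable bundles by Arezzo, Ghigi and Loi \cite{AGL}. Polterovich \cite{Pol} combined it with effective very ampleness to bound $\lam_1$ in terms of $\sigma$ and $n$ for integral K\"ahler classes. Higher eigenvalues were bounded by Kokarev \cite{Kok}, with a constant depending on the target projective space, and by Yuan \cite{Yua}, with a constant depending on the manifold and the K\"ahler class. For $n=1$, where $c_1=1/8$, the best published coefficient for $\lam_1$ in large genus that we know of is $(3-\sqrt5)/2$ \cite{Ros2}; see also \cite{Has} for higher eigenvalues.

The number $c_n$ appears in the K\"ahler versions of Cheng's theorem \cite{Che} due to Li and Wang \cite{LW} and to Munteanu \cite{Mun}. These bound the bottom of the spectrum of a complete manifold under a pointwise lower bound for the bisectional or Ricci curvature. Bounds for universal covers in terms of the minimum of the scalar curvature, under topological assumptions, are proved in \cite{WZ,BDT}. In Theorem \ref{main} the variety may be simply connected, and only the average of the scalar curvature enters.

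The optimality in Theorem \ref{main} concerns the counting function, that is, the range $k=o(\vol(K_X))$. For $n=1$ the constant is also optimal for $\lam_1$ alone, by Hide and Magee \cite{HiM}. For $n\ge2$ we do not prove this; see Remark \ref{first}.

\medskip
The proof runs as follows. A space $W$ of sections of $L$ is filtered at a general point by order of vanishing. Given an inner product on $W$ and weights $b_0\ge b_1\ge\cdots$, we use as test function the Hermitian operator that acts by $b_j$ on the $j$-th graded piece. With one nonzero weight this is the test map of \cite{BLY}. With two, on a curve, it is the map introduced by Ros \cite{Ros1} and used in \cite{KV,Ros2}. We allow a long sequence of weights. The energy of the operator is then bounded by the degrees of the sheaves of jets of $W$. We bound these degrees by counting lattice points in a staircase, and choose the weights so as to nearly saturate a Hardy inequality. Finally we take $W$ to be a stable subspace of $H^0(L)$. The Hilbert--Mumford criterion gives a balanced inner product on it, for which the test function has a small component along every eigenfunction.

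Section 2 computes the energy of the test function, and Section 3 bounds the degrees. The weights are constructed in Section 4. Section 5 treats stability and proves the inequalities above. Section 6 proves optimality, and Section 7 contains the applications.

\medskip
\noindent{\bf List of notations}

\smallskip
\begin{tabular}{lll}
$\deg$; $c_m$ & normalized degree; $m/(4(m+1))$ & \eqref{deg}; \eqref{cm}\\
$W_j(x)$ & sections in $W$ with zero $j$-jet at $x$ & Section 2\\
$\sJ_j$; $\sG_j$ & sheaf of $j$-jets of $W$; its top graded piece & \eqref{JG}\\
$N_j$; $M_j$ & $\rk\sJ_j$; $N_0+\cdots+N_{j-1}$ & \eqref{NM}\\
$Q_j$; $\Phi_b$ & projector onto $W_j(x)^\perp$; the test function & \eqref{Phi}\\
$\|b\|^2$ & $\sum_j b_j^2(N_j-N_{j-1})$ & \eqref{Phi}\\
$\cS$ & staircase of leading exponents & Lemma \ref{stair}
\end{tabular}

\section{Osculating flags and their energy}

Throughout Sections 2 and 3 we fix a compact K\"ahler manifold $(X,\omega)$, a line bundle $L$ and a nonzero subspace $W\subset H^0(L)$.

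For $j\ge0$ let $\sK_j$ be the kernel of the evaluation map $W\otimes\sO_X\to J^j(L)$ to the bundle of $j$-jets. For $j<0$ let $\sK_j=W\otimes\sO_X$. We put
\begin{equation}\label{JG}
\sJ_j=(W\otimes\sO_X)/\sK_j\subset J^j(L),\qquad
\sG_j=\sK_{j-1}/\sK_j\subset\Sym^j\Omega_X\otimes L,
\end{equation}
and
\begin{equation}\label{NM}
N_j=N_j(W)=\rk\sJ_j,\qquad M_j=\sum_{0\le i<j}N_i .
\end{equation}
Thus $N_{-1}=0$, $1=N_0\le N_1\le\cdots$, and $N_j=\dim W$ for large $j$.

Let $U\subset X$ be the set where all the evaluation maps have their generic rank. Its complement is a proper analytic subset. For $x\in U$ the fiber of $\sK_j$ is the space $W_j(x)$ of sections in $W$ vanishing to order greater than $j$ at $x$. After trivializing $L$, the fiber $\sG_j(x)=W_{j-1}(x)/W_j(x)$ is a space of homogeneous polynomials of degree $j$ on $T_xX$.

We begin with a classical property of fundamental forms (cf. \cite{GH}).

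\begin{lemm}\label{diff}
Over $U$, the derivatives of a local holomorphic section of $\sK_{j-1}$ are sections of $\sK_{j-2}$. For $x\in U$ and $j\ge1$, the partial derivatives of an element of $\sG_j(x)$ lie in $\sG_{j-1}(x)$.
\end{lemm}

\begin{proof}
Let $y\mapsto s_y\in W$ be a local section of $\sK_{j-1}$. In local coordinates and a local frame of $L$,
$$s_y(z)=\sum_{|\alpha|\ge j}a_\alpha(y)(z-y)^\alpha$$
with $a_\alpha$ holomorphic. Let $p_y$ be the homogeneous part of degree $j$. The element $\partial s_y/\partial y_l$ of $W$ has the expansion $-(\partial_lp_y)(z-y)+O(|z-y|^j)$. Since every element of $W_{j-1}(x)$ extends to such a local section, both statements follow.
\end{proof}

Now fix a Hermitian inner product on $W$. For $x\in U$ let $Q_j(x)$ be the orthogonal projector onto $W_j(x)^\perp$. Given real numbers $b_0,\ldots,b_J$ with $b_J=0$, we define
\begin{equation}\label{Phi}
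\Phi_b=\sum_{j=0}^{J-1}(b_j-b_{j+1})Q_j,\qquad
\|b\|^2=\sum_{j=0}^{J-1}b_j^2\,(N_j-N_{j-1}).
\end{equation}
Let $G_j(x)$ be the orthogonal complement of $W_j(x)$ in $W_{j-1}(x)$. Then $\Phi_b(x)$ acts by $b_j$ on $G_j(x)$ for $j<J$, and by zero on $W_{J-1}(x)$. We give the Hermitian operators on $W$ the norm $|H|^2=\tr H^2$. Hence $|\Phi_b|=\|b\|$ on $U$.

\begin{prop}\label{energy}
The map $\Phi_b$ belongs to the Sobolev space $W^{1,2}$ on $X$, and
$$\frac1{\Vol(X)}\int_X|d\Phi_b|^2dv\le\sum_{j=0}^{J-1}(b_j-b_{j+1})^2\deg\sJ_j .$$
\end{prop}

\begin{proof}
Fix $x\in U$. For $y$ near $x$, the space $W_j(y)$ is the graph of a linear map $Z_j(y):W_j(x)\to W_j(x)^\perp$. It is holomorphic in $y$ and vanishes at $x$. At $x$ we have
\begin{equation}\label{dQ}
dQ_j=-(dZ_j+dZ_j^*).
\end{equation}
The map $dZ_j$ sends $s\in W_j(x)$ to the derivative, modulo $W_j(x)$, of any local section of $\sK_j$ through $s$. By Lemma \ref{diff} it takes values in $G_j(x)$ and vanishes on $W_{j+1}(x)$. So, with respect to $W=\bigoplus_iG_i(x)$, the only nonzero blocks of $dQ_j$ are those in positions $(j,j+1)$ and $(j+1,j)$. The $dQ_j$ are therefore mutually orthogonal, as for the associated curves of a holomorphic curve \cite{EW}. We obtain
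\begin{equation}\label{orth}
|d\Phi_b|^2=\sum_{j<J}(b_j-b_{j+1})^2|dQ_j|^2\quad\text{on }U.
\end{equation}

Let $\{s_I\}$ be the images of an orthonormal basis of $\Lambda^{N_j}W$ in $H^0(\det\sJ_j)$. The expression $\Theta_j=\sqrt{-1}\,\partial\bar\partial\log\sum|s_I|^2$, computed in local frames, defines a closed positive current in the class $2\pi c_1(\sJ_j)$. It is smooth on $U$. By the Cauchy--Binet formula, near $x$ it has the potential $\log\det(1+Z_jZ_j^*)$. Thus $\Theta_j=\sqrt{-1}\,\tr(dZ_j\wedge dZ_j^*)$ at $x$, and \eqref{dQ} gives
$$|dQ_j|^2\,dv=2\,\Theta_j\wedge\frac{\omega^{n-1}}{(n-1)!}\quad\text{on }U.$$
Since $\Theta_j$ is positive on all of $X$,
$$\int_U|dQ_j|^2dv\le\frac{4\pi\,c_1(\sJ_j)\cdot[\omega]^{n-1}}{(n-1)!}=\Vol(X)\cdot\deg\sJ_j .$$
Finally, $X\setminus U$ is closed and has zero $(2n-1)$-dimensional Hausdorff measure, so it is removable for $W^{1,2}$. Hence the bounded map $\Phi_b$ is in $W^{1,2}$ on $X$, and \eqref{orth} gives the inequality.
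\end{proof}

\section{Staircases and a Pl\"ucker inequality}

On a curve the degrees of the $\sJ_j$ are given by the Pl\"ucker formulas. In higher dimension $\sG_j$ can be a proper subsheaf of $\Sym^j\Omega_X\otimes L$ of any rank, and we need a bound that is insensitive to its position.

\begin{defi}
A subset $\cS\subset\NN^n$, where $0\in\NN$, is a \emph{staircase} if $\alpha-e_l\in\cS$ whenever $\alpha\in\cS$ and $\alpha_l>0$. Here $e_l$ is the $l$-th unit vector. We write $\cS_{\le j}=\{\alpha\in\cS\mid|\alpha|\le j\}$.
\end{defi}

Choose $x\in U$, a basis $z_1,\ldots,z_n$ of the cotangent space at $x$, and a translation invariant total order on $\ZZ^n$. The \emph{leading exponent} of a nonzero polynomial is the smallest exponent occurring in it.

\begin{lemm}\label{stair}
The set $\cS$ of leading exponents of the nonzero elements of the spaces $\sG_j(x)$, $j\ge0$, is a staircase with $|\cS_{\le j}|=N_j$. For all $j$ and $l$,
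\begin{equation}\label{moment}
\sum_{\alpha\in\cS_{\le j}}\alpha_l\ \le\ \sum_{\alpha\in\cS_{\le j}}(j-|\alpha|)\ =\ M_j .
\end{equation}
\end{lemm}

\begin{proof}
A finite dimensional space of polynomials has as many leading exponents as its dimension, so $|\cS_{\le j}|=N_j$. If $p\in\sG_j(x)$ has leading exponent $\alpha$ and $\alpha_l>0$, then $\partial_lp$ has leading exponent $\alpha-e_l$. By Lemma \ref{diff}, $\cS$ is a staircase.

The equality in \eqref{moment} holds because $\alpha\in\cS_{\le j}$ is counted in $N_i$ for exactly $j-|\alpha|$ indices $i<j$. For the inequality, we divide $\cS_{\le j}$ into its intersections with the lines in direction $e_l$. Each is a segment $\{\beta+ie_l\mid0\le i\le q\}$ with $\beta_l=0$ and $|\beta|+q\le j$. On this segment $j-|\beta+ie_l|\ge q-i$, and $\sum_{i=0}^q(q-i)=\sum_{i=0}^qi$. Summing over the segments proves the Lemma.
\end{proof}

\begin{coro}\label{growth}
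Suppose that the meromorphic map defined by $W$ has image of dimension at most $m$. Then for all $j\ge0$,
$$N_j\le(j+1)^m\qquad\text{and}\qquad jN_j\le(m+1)M_j .$$
\end{coro}

\begin{proof}
Take $x$ general and trivialize $L$ near $x$ by a section in $W$. By the constant rank theorem there are local coordinates in which every section in $W$ is a function of $z_1,\ldots,z_m$ only. For these coordinates $\cS\subset\NN^m\times\{0\}$, which gives the first inequality. Summing \eqref{moment} over $l\le m$ gives
$$jN_j-M_j=\sum_{\alpha\in\cS_{\le j}}|\alpha|\le mM_j,$$
which is the second.
\end{proof}

We will use the following consequence of the existence of Hermitian--Einstein metrics on stable reflexive sheaves \cite{BS}. On a compact K\"ahler manifold, the reflexive hulls of tensor products and of symmetric powers of slope semistable torsion free sheaves are slope semistable.

\begin{prop}\label{plucker}
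For all $j\ge0$ we have $\deg\sJ_j\le N_j\deg L+M_j\,\sigma^+$.
\end{prop}

\begin{proof}
Let $0=\sF_0\subset\cdots\subset\sF_q=\Omega_X$ be the Harder--Narasimhan filtration. Let $\mu_1\ge\cdots\ge\mu_n$ be the slopes of its factors, each repeated according to the rank. The sum of the positive $\mu_l$ is the degree of one of the $\sF_a$, so
\begin{equation}\label{plus}
\sum_l\max(\mu_l,0)\le\sigma^+ .
\end{equation}

Outside an analytic set of codimension at least two the $\sF_a$ are subbundles. There we choose local frames $z_1,\ldots,z_n$ of $\Omega_X$ such that each $\sF_a$ is spanned by an initial segment, and give $z^\alpha$ the weight $\mu\cdot\alpha=\sum\mu_l\alpha_l$. The monomials of degree $i$ and weight at least $w$ span a subbundle of $\Sym^i\Omega_X$ that does not depend on the frame. It is a sum of products of the $\sF_a$, so it extends to a saturated coherent subsheaf on $X$. Outside codimension two, the graded piece of weight $w$ of this filtration is a direct sum of sheaves
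$$\bigotimes_a\Sym^{i_a}(\sF_a/\sF_{a-1})$$
of slope $w$. It is therefore semistable of slope $w$.

We restrict the filtration to $\sG_i\otimes L^{-1}$. Its graded piece of weight $w$, of rank $r_{i,w}$ say, is a subsheaf of the piece just described. Hence
$$\deg\sG_i\le\rk\sG_i\cdot\deg L+\sum_ww\,r_{i,w}.$$
At a general point $x$ the ranks $r_{i,w}$ can be computed in the fiber. We order exponents by weight, breaking ties lexicographically, and let $\cS$ be the resulting staircase at $x$. Then $r_{i,w}$ is the number of $\alpha\in\cS$ with $|\alpha|=i$ and $\mu\cdot\alpha=w$. Summing over $i\le j$ gives
$$\deg\sJ_j\le N_j\deg L+\sum_{l=1}^n\mu_l\sum_{\alpha\in\cS_{\le j}}\alpha_l .$$
The Proposition now follows from \eqref{moment} and \eqref{plus}.
\end{proof}

\section{Main estimate for the weights}

In this section we choose the weights $b_j$. If the staircase were all of $\NN^m$, then $M_j$ would be asymptotic to a multiple of $j^{m+1}$. The best weights would then come from the Hardy inequality
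$$\int_0^\infty x^{m+1}a'(x)^2dx\ \ge\ c_m\int_0^\infty(x^{m+1})''\,a(x)^2dx,$$
whose constant is sharp. The staircases that occur can have any shape, and their rate of growth can vary with $j$. We show that the inequality of Corollary \ref{growth} is enough to approach $c_m$, at a uniform rate.

\begin{prop}\label{weights}
Let $m\ge1$ and $A\ge1$ be integers, let $0<\eta\le1$, and put
$$T=\bigl\lceil e^{30m/\sqrt\eta}\,\bigr\rceil,\qquad J=TA .$$
Let $0=N_{-1}<N_0\le N_1\le\cdots$ satisfy $jN_j\le(m+1)M_j$ for all $j\ge0$, where $M_j=\sum_{0\le i<j}N_i$. Then there are numbers $1=b_0=\cdots=b_A\ge b_{A+1}\ge\cdots\ge b_J=0$ such that
\begin{equation}\label{hardy}
\sum_{j=0}^{J-1}(b_j-b_{j+1})^2M_j\le(c_m+\eta)\|b\|^2
\end{equation}
and
\begin{equation}\label{mass}
N_{J-1}\le(m+1)T^m\|b\|^2 .
\end{equation}
\end{prop}

We first prove an elementary inequality.

\begin{lemm}\label{quad}
For $f\ge0$ and $1\le\kappa\le m+1$,
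$$c_m(f+\kappa)^2-(\kappa-1)f\ \ge\ \frac{(f-m-1)^2}{80m^2}.$$
\end{lemm}

\begin{proof}
Put $\delta=m+1-\kappa\in[0,m]$. The left hand side equals
$$c_m(f-\kappa)^2+\frac{f\delta}{m+1},$$
and $c_m\ge1/8$. If $f\ge1/2$, then $\delta^2\le2mf\delta$. If $f<1/2$, then $(f-\kappa)^2\ge1/4$, so $\delta^2\le4m^2(f-\kappa)^2$. In both cases
$$(f-m-1)^2\le2(f-\kappa)^2+2\delta^2\le10m^2(f-\kappa)^2+4mf\delta .$$
Since $4m(m+1)\le80m^2$, the Lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weights}]
Let $M(x)$ be the function on $[0,\infty)$ with $M(j)=M_j$ that is linear between consecutive integers. Its slope on $(j,j+1)$ is $N_j$. Since $M$ is convex and $M(0)=0$, we have $xM'\ge M$. On $(j,j+1)$ we also have
$$xM'=jN_j+(x-j)N_j\le(m+1)\bigl(M_j+(x-j)N_j\bigr)=(m+1)M .$$
On $[A,\infty)$ we use the variable $y=\log(x/A)$, and denote $d/dy$ by a dot. We put $P=M/x$ and $\kappa=xM'/M$. Then
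\begin{equation}\label{P}
1\le\kappa\le m+1,\qquad M'=\kappa P,\qquad \dot P=(\kappa-1)P .
\end{equation}

Let $a$ be a non-increasing Lipschitz function that equals $1$ for $x\le A$ and $0$ for $x\ge J$. Let $b_j$ be its value at $x=j$. By the Cauchy--Schwarz inequality on each interval $(j,j+1)$,
$$\sum_{j<J}(b_j-b_{j+1})^2M_j\le\int_A^JM\,\Bigl(\frac{da}{dx}\Bigr)^2dx=\int_0^{\infty}P\dot a^2\,dy .$$
By summation by parts,
$$\|b\|^2=\sum_{j<J}N_j(b_j^2-b_{j+1}^2)=-\int_A^JM'\,\frac{d(a^2)}{dx}\,dx=-2\int_0^\infty\kappa Pa\dot a\,dy .$$
Put $c=c_m+\eta$. For \eqref{hardy} it is thus enough to find such an $a$ with
\begin{equation}\label{goal}
\int_0^\infty\bigl(P\dot a^2+2c\kappa Pa\dot a\bigr)\,dy\le0 .
\end{equation}

Let $f$ be the solution of
$$\dot f=\frac{(f-m-1)^2}{80m^2}+\eta,\qquad f(0)=0 .$$
It increases to $+\infty$ in time less than
$$\int_\RR\frac{du}{u^2/(80m^2)+\eta}=\frac{\pi\sqrt{80}\,m}{\sqrt\eta}<\frac{29m}{\sqrt\eta}.$$
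Let $Y$ be the time at which $f(Y)=e^m/c$. Then $Y+1\le\log T$. By Lemma \ref{quad} and $f+\kappa\ge1$,
\begin{equation}\label{riccati}
\dot f+(\kappa-1)f\le c(f+\kappa)^2\quad\text{on }[0,Y].
\end{equation}

From now on we regard $a$ and $P$ as functions of $y$. We define $a$ on $[0,Y]$ by $a(0)=1$ and $\dot a=-c(f+\kappa)a$. We set $a(y)=a(Y)(Y+1-y)$ on $[Y,Y+1]$, and $a=0$ afterwards. This function has the required form.

On $[0,Y]$, \eqref{P} and \eqref{riccati} give
$$\frac{d}{dy}(a^2Pf)=a^2P\bigl(\dot f+(\kappa-1)f-2c(f+\kappa)f\bigr)\le c\,a^2P(f+\kappa)(\kappa-f).$$
Therefore
$$P\dot a^2+2c\kappa Pa\dot a=c^2a^2P(f+\kappa)(f-\kappa)\le-c\,\frac{d}{dy}(a^2Pf).$$
So $[0,Y]$ contributes at most $-e^ma(Y)^2P(Y)$ to \eqref{goal}. On $[Y,Y+1]$ we have $P\le e^mP(Y)$ by \eqref{P}, and $a\dot a\le0$. This interval contributes at most $e^ma(Y)^2P(Y)$. This proves \eqref{goal}, and hence \eqref{hardy}.

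Finally, $\|b\|^2\ge N_A$, and \eqref{P} gives $M_J/J\le T^mM_A/A$. Thus
$$N_{J-1}\le N_J\le(m+1)\frac{M_J}{J}\le(m+1)T^m\frac{M_A}{A}\le(m+1)T^mN_A,$$
which proves \eqref{mass}.
\end{proof}

\section{Stability of linear systems and the count of eigenvalues}

In this section we prove Theorem \ref{general} and the inequalities of Theorem \ref{main}. It remains to choose $W$ and its inner product. We call a Borel probability measure $\nu$ on $X$ \emph{admissible} if it vanishes on every proper analytic subset.

\begin{defi}
A nonzero subspace $W\subset H^0(L)$ is \emph{$j$-stable} if for all subspaces $0\ne W'\subsetneq W$,
$$\frac{N_j(W')}{\dim W'}>\frac{N_j(W)}{\dim W}.$$
\end{defi}

Among the nonzero subspaces of $H^0(L)$ that minimize $N_j(W)/\dim W$, any one of least dimension is $j$-stable. So there is always a $j$-stable $W$ with
\begin{equation}\label{small}
\frac{N_j(W)}{\dim W}\le\frac{N_j(H^0(L))}{h^0(L)} .
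\end{equation}

The next Lemma is the Hilbert--Mumford criterion \cite{MFK} together with the Kempf--Ness theorem \cite{KN}, for a measure on a Grassmannian. Results of this kind are known (cf. \cite{Wan,BG}), and their use in eigenvalue estimates goes back to \cite{Her,BLY,AGL}. We give the proof in the form we need.

\begin{lemm}\label{balance}
Let $W$ be $j$-stable and let $\nu$ be admissible. Then $W$ has a Hermitian inner product for which
$$\int_XQ_j\,d\nu=\tau\cdot\mathrm{id}_W,\qquad\tau=\frac{N_j(W)}{\dim W}.$$
\end{lemm}

\begin{proof}
Put $N=N_j(W)$ and $d=\dim W$. The case $d=1$ is trivial, so let $d\ge2$. For $x\in U$ let $E_x\subset W\dual$ be the annihilator of $W_j(x)$. An inner product identifies $W$ antilinearly with $W\dual$, and $Q_j(x)$ with the orthogonal projector onto $E_x$. So it suffices to find an inner product on $W\dual$ for which these projectors have average $\tau\cdot\mathrm{id}$.

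Fix any inner product on $W\dual$, and let $\xi_x$ be a unit vector in $\Lambda^NE_x$. For $g\in SL(W\dual)$ we put
$$F(g)=\int_X\log|g\,\xi_x|^2\,d\nu(x).$$
This is a smooth function, invariant under left multiplication by the special unitary group.

Let $H\ne0$ be a traceless Hermitian operator, with eigenvalues $h_1\ge\cdots\ge h_d$ and orthonormal eigenvectors $u_1,\ldots,u_d$. Expanding $\xi_x=\sum\xi_{x,I}u_I$ in the induced basis, we have
$$\log|e^{sH/2}\xi_x|^2=\log\sum_I|\xi_{x,I}|^2e^{sh_I},\qquad h_I=\sum_{i\in I}h_i .$$
This function of $s$ is convex and vanishes at $0$. Its slope at $+\infty$ is the largest $h_I$ with $\xi_{x,I}\ne0$. Let $W^{(i)}\subset W$ be the annihilator of $u_{i+1},\ldots,u_d$, so that $\dim W^{(i)}=i$. Let $\rho_i(x)$ be the dimension of the image of $E_x$ in $(W^{(i)})\dual$. Putting a basis of $E_x$ in echelon form, we see that the slope is
$$\sum_{i=1}^{d-1}(h_i-h_{i+1})\rho_i(x)+Nh_d .$$

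The number $\rho_i(x)$ is the rank of the $j$-jet map of $W^{(i)}$ at $x$. It equals $N_j(W^{(i)})$ outside a proper analytic subset, hence $\nu$-almost everywhere. By stability $N_j(W^{(i)})>\tau i$ for $0<i<d$. By dominated convergence,
$$\lim_{s\to\infty}\frac{F(e^{sH/2})}{s}>\tau\Bigl(\sum_{i=1}^{d-1}(h_i-h_{i+1})\,i+d\,h_d\Bigr)=\tau\tr H=0 .$$

Thus for each $H$ of norm one there is an $s_H>0$ with $F(e^{s_HH'/2})>1$ for all $H'$ near $H$. By convexity, $F(e^{sH'/2})\ge s/s_H$ for these $H'$ and all $s\ge s_H$. The unit sphere is compact, so $F(e^{H/2})\to\infty$ as $|H|\to\infty$. By the polar decomposition, $F$ has a minimum at some $g_0$.

Let $\Pi_x$ be the orthogonal projector onto $g_0E_x$. Differentiating $F(e^{sH/2}g_0)$ at $s=0$ gives $\int\tr(H\Pi_x)\,d\nu=0$ for all traceless Hermitian $H$. So $\int\Pi_x\,d\nu$ is a scalar, and the scalar is $\tau$ by taking traces. The inner product $\langle g_0\,\cdot\,,g_0\,\cdot\,\rangle$ has the required property.
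\end{proof}

We can now assemble the test function.

\begin{prop}\label{test}
Given $m\ge1$, there is a $C>0$ such that the following holds. Let $X$, $L$, $t$ and $\eps$ be as in Theorem \ref{general}, and let $\nu$ be admissible. Then there is a $W^{1,2}$ map $\Phi$ from $X$ to the unit sphere of a Euclidean space, smooth outside a proper analytic subset, such that
\begin{equation}\label{test1}
\frac1{\Vol(X)}\int_X|d\Phi|^2dv\le\Bigl(c_m+\frac{3\eps}4\Bigr)t,
\end{equation}
and such that for all real $u\in L^2(\nu)$,
\begin{equation}\label{test2}
\Bigl|\int_Xu\,\Phi\,d\nu\Bigr|^2\le\beta\int_Xu^2d\nu,\qquad
\beta=\frac\eps8\,e^{C/\sqrt\eps}\,\frac{(1+t^{-1}\deg L)^m}{h^0(L)} .
\end{equation}
\end{prop}

\begin{proof}
Since $L$ has a nonzero section, $\deg L\ge0$. We put
$$\eta=\frac\eps4,\qquad A=\Bigl\lfloor\frac{(m+1)\deg L}{\eta t}\Bigr\rfloor+1\le\frac{m+1}\eta\,(1+t^{-1}\deg L),$$
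and take $T$ and $J=TA$ as in Proposition \ref{weights}. These numbers do not depend on the choice of a subspace.

Choose a $(J-1)$-stable $W\subset H^0(L)$ satisfying \eqref{small}, and give it the inner product of Lemma \ref{balance}. By Corollary \ref{growth} applied to $H^0(L)$,
\begin{equation}\label{tau}
\int_XQ_{J-1}\,d\nu=\tau\cdot\mathrm{id}_W,\qquad\tau\le\frac{J^m}{h^0(L)} .
\end{equation}
The map defined by $W$ also has image of dimension at most $m$. By Corollary \ref{growth}, Proposition \ref{weights} applies to the sequence $N_j=N_j(W)$. Let $b$ be the resulting weights, and put $\Phi=\Phi_b/\|b\|$.

For $j\ge A$ we have $N_j\deg L\le(m+1)M_j\deg L/A\le\eta tM_j$. By Proposition \ref{plucker},
$$\deg\sJ_j\le(1+\eta)\,tM_j\qquad\text{for }j\ge A .$$
For $j<A$ we have $b_j=b_{j+1}$. By Proposition \ref{energy} and \eqref{hardy}, the left hand side of \eqref{test1} is at most $(1+\eta)(c_m+\eta)t\le(c_m+3\eta)t$. This proves \eqref{test1}.

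We have $0\le\Phi_b\le Q_{J-1}$ as operators. So the symmetric kernel $R(x,x')=\tr(\Phi(x)\Phi(x'))$ is non-negative. By \eqref{tau} and \eqref{mass},
$$\int_XR(x,x')\,d\nu(x')\le\frac{\tau\tr\Phi_b(x)}{\|b\|^2}\le\frac{\tau N_{J-1}}{\|b\|^2}\le\beta_0,
\qquad\beta_0=\frac{(m+1)T^{2m}A^m}{h^0(L)} .$$
Using $2|u(x)u(x')|\le u(x)^2+u(x')^2$, we get
$$\Bigl|\int u\,\Phi\,d\nu\Bigr|^2=\iint u(x)u(x')R(x,x')\,d\nu\,d\nu\le\beta_0\int u^2d\nu .$$
By the definition of $T$ there is a $C$, depending only on $m$, such that
$$(m+1)^{m+1}\eta^{-m}T^{2m}\le\frac\eps8\,e^{C/\sqrt\eps}\qquad\text{for all }0<\eps\le1 .$$
With this $C$ we have $\beta_0\le\beta$, which proves \eqref{test2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We apply Proposition \ref{test} with $\nu=dv/\Vol(X)$. Let $u_0,u_1,\ldots$ be an orthonormal basis of $L^2(\nu)$ consisting of real eigenfunctions, and put $w_k=|\int u_k\Phi\,d\nu|^2$. Then $w_k\le\beta$ and $\sum w_k=1$. With $\Lambda=(c_m+\eps)t$,
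$$\Bigl(c_m+\frac{3\eps}4\Bigr)t\ \ge\ \int_X|d\Phi|^2d\nu\ =\ \sum_k\lam_kw_k\ \ge\ \Lambda\bigl(1-\beta\,\cN(\Lambda)\bigr).$$
Hence $\beta\,\cN(\Lambda)\ge\frac{\eps}{4(c_m+\eps)}\ge\frac\eps8$. This is the assertion.
\end{proof}

To pass to the scalar curvature we use a theorem of Campana and P\u aun \cite{CP}: \emph{if $X$ is a projective manifold with $K_X$ pseudoeffective, then every torsion free quotient of $\Omega_X$ has pseudoeffective determinant.} Such a quotient has non-negative degree for every K\"ahler class. Saturating a subsheaf does not lower its degree. Therefore
\begin{equation}\label{psef}
\sigma^+=\sigma\quad\text{if $X$ is projective and $K_X$ is pseudoeffective.}
\end{equation}

\begin{proof}[Proof of \eqref{count} and \eqref{rate}]
Since $K_X$ is big, $\sigma>0$. By \eqref{psef} we may apply Theorem \ref{general} with $m=n$, $t=\sigma$ and $L=rK_X$. We get
$$\cN\bigl((c_n+\eps)\sigma\bigr)\ge e^{-C/\sqrt\eps}\,\frac{h^0(rK_X)}{(1+r)^n}.$$
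Letting $r\to\infty$ and replacing $C$ by $C+\log n!$ proves \eqref{count}.

Suppose $1\le k<e^{-C}\vol(K_X)$. Then $\eps_0=C^2/\log^2(\vol(K_X)/k)<1$. For $\eps_0<\eps\le1$ the right hand side of \eqref{count} exceeds $k$, so $\lam_k\le(c_n+\eps)\sigma$. Letting $\eps\to\eps_0$ proves \eqref{rate}.
\end{proof}

\section{Ball quotients and optimality of the constant}

Let $\mathbb B^n$ be complex hyperbolic space with holomorphic sectional curvature $-4$. Its scalar curvature is $-4n(n+1)$, and its spectrum is $[n^2,\infty)$. By Borel \cite{Bor} it has a smooth compact quotient $X_1=\Gamma_1\backslash\mathbb B^n$. The group $\Gamma_1$ is finitely generated and linear, hence residually finite. We choose normal subgroups $\Gamma_1\supset\Gamma_2\supset\cdots$ of finite index with trivial intersection, and put $X_i=\Gamma_i\backslash\mathbb B^n$.

Each $X_i$ has ample canonical bundle, and $c_n\sigma=n^2$. Both $\Vol(X_i)$ and $\vol(K_{X_i})=K_{X_i}^n$ are fixed multiples of $[\Gamma_1:\Gamma_i]$, which tends to infinity. So the following case of the limit multiplicity theorem \cite{DW} completes the proof of Theorem \ref{main}. We recall the short argument.

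\begin{lemm}\label{limit}
For every $\Lambda<n^2$ we have $\cN_{X_i}(\Lambda)/\Vol(X_i)\to0$.
\end{lemm}

\begin{proof}
Let $p_s(x,x')$ be the heat kernel of $\mathbb B^n$. The number $p(s)=p_s(x,x)$ does not depend on $x$. By the spectral theorem, $p(s)\le e^{-(s-1)n^2}p(1)$ for $s\ge1$. Let $D$ be a fundamental domain for $\Gamma_1$. Since $\Gamma_i$ is normal,
$$\frac1{\Vol(X_i)}\sum_ke^{-s\lam_k(X_i)}=\frac1{\Vol(X_1)}\int_D\sum_{\gamma\in\Gamma_i}p_s(x,\gamma x)\,dv .$$
By dominated convergence this tends to $p(s)$. Hence
$$\limsup_i\frac{\cN_{X_i}(\Lambda)}{\Vol(X_i)}\le e^{s\Lambda}p(s),$$
and the right hand side tends to zero as $s\to\infty$.
\end{proof}

\begin{rema}\label{first}
Lemma \ref{limit} allows a few eigenvalues below $n^2$. A sequence of compact ball quotients with volume tending to infinity and $\lam_1\to n^2$ would show that $c_n$ is optimal for $\lam_1$ alone. For $n=1$ such a sequence exists \cite{HiM}. For $n\ge2$ we do not know of one.
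\end{rema}

\section{Kodaira dimension, polarized metrics and Steklov eigenvalues}

Our first application shows that the optimal constant is governed by the Kodaira dimension.

\begin{coro}\label{kodaira}
Let $X$ be a projective manifold of Kodaira dimension $m\ge1$, with any K\"ahler metric. Then for all $r\ge1$ and $0<\eps\le1$,
$$\cN\bigl((c_m+\eps)\sigma\bigr)\ge e^{-C/\sqrt\eps}\,\frac{h^0(rK_X)}{(1+r)^m},$$
where $C$ depends only on $m$. In every dimension $n\ge m$, the constant $c_m$ cannot be lowered.
\end{coro}

\begin{proof}
A multiple of $K_X$ is a nonzero effective divisor, so $\sigma^+=\sigma>0$ by \eqref{psef}. The inequality is trivial if $h^0(rK_X)=0$. Otherwise it is Theorem \ref{general} for $L=rK_X$ and $t=\sigma$.

For optimality we take $X_i\times B$, where $X_i$ is the tower of Section 6 in dimension $m$ and $B$ is a fixed flat abelian variety of dimension $n-m$. Then $c_m\sigma=m^2$. For a fixed large $r$, the number $h^0(rK_{X_i\times B})=\chi(X_i,rK_{X_i})$ is a fixed positive multiple of $\Vol(X_i)$. Since $\cN_{X_i\times B}(\Lambda)\le\cN_{X_i}(\Lambda)\,\cN_B(\Lambda)$, the claim follows from Lemma \ref{limit}.
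\end{proof}

When the K\"ahler class is algebraic, we obtain a bound for every eigenvalue in terms of $\sigma$ and the Riemannian volume.

\begin{coro}\label{polarized}
Let $X$ be a projective $n$-fold with $K_X$ pseudoeffective, and suppose that $[\omega]$ lies in the real span of the N\'eron--Severi group. Then for all $k\ge1$ and $0<\eps\le1$,
$$\lam_k\le(c_n+\eps)\,\max\Bigl\{\sigma,\ e^{C/\sqrt\eps}\Bigl(\frac{k}{\Vol(X)}\Bigr)^{1/n}\Bigr\},$$
where $C$ depends only on $n$.
\end{coro}

\begin{proof}
Let $t>\sigma$, and let $C_0$ be the constant of Theorem \ref{general} for $m=n$. Applying that Theorem to the powers of an ample line bundle $L$ gives
$$\cN\bigl((c_n+\eps)t\bigr)\ge e^{-C_0/\sqrt\eps}\,\frac{L^n}{n!}\Bigl(\frac t{\deg L}\Bigr)^n .$$
The right hand side depends continuously on the ray of $c_1(L)$, and ample rays approximate the ray of $[\omega]$. Hence
$$\cN\bigl((c_n+\eps)t\bigr)\ge e^{-C_0/\sqrt\eps}\,\Vol(X)\Bigl(\frac t{4\pi n}\Bigr)^n .$$
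Put $C=C_0/n+\log(4\pi n)$. If $t$ is larger than the maximum in the statement, the right hand side exceeds $k$, so $\lam_k\le(c_n+\eps)t$. This proves the Corollary.
\end{proof}

\begin{rema}
The assumption on $K_X$ cannot be dropped. On $X_i\times\PP^1$, with $X_i$ as in Section 6, scale the round metric so that $\sigma=0$. The conclusion of Corollary \ref{polarized} would bound $\cN(\Lambda)/\Vol$ from below for each $\Lambda>0$, contrary to Lemma \ref{limit}. For an arbitrary projective manifold the Corollary holds with $\sigma^+$ in place of $\sigma$, by the same proof.
\end{rema}

\begin{coro}
Fix $n$ and $c>c_n$. The projective $n$-folds of general type that carry a K\"ahler metric with $\lam_1\ge c\,\sigma$ form a birationally bounded family.
\end{coro}

\begin{proof}
Take $0<\eps\le1$ with $c_n+\eps<c$. For such a metric $\cN((c_n+\eps)\sigma)=1$, so $\vol(K_X)\le e^{C/\sqrt\eps}$ by \eqref{count}. By the work of Hacon and McKernan \cite{HM} and of Takayama \cite{Tak}, following Tsuji, the $n$-folds of general type with bounded canonical volume are birationally bounded.
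\end{proof}

Finally we use the freedom in the choice of $\nu$. For a domain $D\subset X$ with smooth nonempty boundary, let $0=s_0<s_1\le\cdots$ be its Steklov eigenvalues, that is, the eigenvalues of its Dirichlet-to-Neumann operator.

\begin{coro}
Let $X$, $\omega$, $\eps$ and $C$ be as in Theorem \ref{main}. For every such $D$ there are at least $e^{-C/\sqrt\eps}\vol(K_X)$ indices $k$ with
$$s_k\cdot\mathrm{Area}(\partial D)\le-(c_n+\eps)\int_X\Scal\,dv .$$
\end{coro}

\begin{proof}
Proper analytic subsets have real codimension at least two, so the normalized area measure $\nu$ of $\partial D$ is admissible. Let $\Phi$ be given by Proposition \ref{test} for $m=n$, $L=rK_X$ and $t=\sigma$. Let $u_k$ be real Steklov eigenfunctions forming an orthonormal basis of $L^2(\nu)$, and put $w_k=|\int u_k\Phi\,d\nu|^2$. The harmonic extension minimizes the energy, so
$$\mathrm{Area}(\partial D)\sum_ks_kw_k\le\int_D|d\Phi|^2dv\le\Bigl(c_n+\frac{3\eps}4\Bigr)\sigma\Vol(X).$$
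Since $w_k\le\beta$ and $\sum w_k=1$, we conclude as in the proof of Theorem \ref{general}, and then let $r\to\infty$.
\end{proof}

\end{document}
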